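\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[a4paper, total={6in, 8in}]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\QQ}{\mathcal{Q}}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{On the minimum number of distinct cross-ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite set $A$ of at least four complex numbers determines $\gg |A|^3$ distinct cross-ratios. This is best possible up to the constant, and settles a conjecture of Iosevich, Roche-Newton and Rudnev with no logarithmic loss. The previous exponent was $2+\frac{2}{11}$. The proof places $A$ in a number field and combines the product formula with the Szemer\'edi--Trotter theorem.

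It follows that $N$ points of the real or complex plane, not all on one line through the origin, determine $\gg N^{3/4}$ distinct areas of triangles with a vertex at the origin. We also improve the growth estimate for $\sin(A-A)$ under multiplication.
\end{abstract}
\maketitle

\section{Introduction and results}

The cross-ratio of four distinct complex numbers is
$$
[a,b,c,d]:=\frac{(a-b)(c-d)}{(a-c)(b-d)}.
$$
Throughout, a \emph{quadruple} is ordered and has distinct entries. For a finite set $A\subset\C$ we denote by $C[A]$ the set of cross-ratios of its quadruples. The notations $X\ll Y$, $Y\gg X$ and $X=O(Y)$ all mean that $|X|$ is at most a constant times $Y$. Logarithms are natural.

\medskip
Two quadruples have equal cross-ratios exactly when a M\"obius transformation takes one to the other, and we then call them \emph{congruent}. So $|C[A]|$ counts the projectively different quadruples in $A$. An arithmetic or geometric progression has $O(|A|^3)$ of them, because a quadruple can be moved along the progression. Iosevich, Roche-Newton and Rudnev \cite{IRR} suggested that no set does substantially better, and Rudnev \cite{R} raised the possibility that this holds with no logarithmic correction.

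\begin{conjecture}\label{conj}
Every finite set $A\subset\C$ with $|A|\geq4$ satisfies $|C[A]|\gg|A|^3$.
\end{conjecture}

The bound $|C[A]|\gg|A|^2$ follows from the work of Solymosi and Tardos \cite{ST} on rich M\"obius transformations, and was found again over the reals by Jones \cite{J}. Rudnev \cite{R} counted congruent pentuples and obtained
$$
|C[A]|\gg|A|^{2+\frac2{11}}\log^{-\frac6{11}}|A|.
$$
For real $A$ an incidence theorem of Sharir and Solomon \cite{SS} removes the logarithm. We know of no later improvement of the exponent. Meanwhile the sum-product conjecture over $\R$ has been disproved by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}, using number fields of large degree. Our main result shows that cross-ratios admit no such counterexample.

\begin{theorem}\label{main}
There is an absolute constant $\kappa>0$ such that every finite set $A$ of at least four complex numbers satisfies $|C[A]|\geq\kappa|A|^3$.
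\end{theorem}

The theorem strengthens two applications of cross-ratios given in \cite{R}. Let $\omega$ be the standard symplectic form on $\C^2$, and let $\omega[E]$ be the set of its values on pairs of points of $E$. For real $E$ these are twice the oriented areas of triangles with one vertex at the origin and two in $E$.

\begin{corollary}\label{areas}
If a finite set $E\subset\C^2$ is not contained in a line through the origin, then $|\omega[E]|\gg|E|^{3/4}$.
\end{corollary}

The earlier exponents were $\frac9{13}$ in \cite{IRR} and $\frac{96}{137}$ in \cite{R}. In the next statement, where $\sin D$ is taken with both signs, the exponent in \cite{R} was $1+\frac7{110}$.

\begin{corollary}\label{sines}
Let $A\subset\R/\pi\mathbb Z$ be finite and $D=A-A$. Then $|\sin D\cdot\sin D|\gg|D|^{9/8}$.
\end{corollary}

The starting point of the proof is borrowed from OpenAI's work on the weak pinned distance conjecture \cite{OAI}. One moves the set to a number field, expresses the proximity of two points at each place through the cells containing both, and reads the product formula as a variance estimate. Our Lemma \ref{sieve} is an estimate of this kind. It is also a relative of Gallagher's larger sieve \cite{Ga} and of the energy method for equidistribution of points of small height \cite{FRL}. Lemma \ref{fixed} is in the spirit of Breuillard's height gap theorem \cite{Br}. No result of these four papers is assumed.

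\section{Proofs of main results}

\subsubsection*{Preliminaries}
We quote three theorems, recall some hyperbolic geometry, and then describe the plan. The first theorem is due to Szemer\'edi and Trotter \cite{SzT} over $\R$, and to T\'oth \cite{To} and Zahl \cite{Zh} over $\C$.

\begin{theorem}\label{szt}
The number of incidences between $P$ points and $N$ lines in $\C^2$ is $O((PN)^{2/3}+P+N)$. In particular, if $|B|\leq n$ and $2\leq r\leq n$, then $O(n^4/r^3)$ lines contain $r$ or more points of $B\times B$.
\end{theorem}

Let $\Ht$ denote the absolute logarithmic Weil height.

\begin{theorem}[Zagier \cite{Za}]\label{zagier}
If $\lambda$ is algebraic and $\lambda\notin\{0,1,e^{\pm\pi i/3}\}$, then $\Ht(\lambda)+\Ht(1-\lambda)\geq\frac12\log\frac{1+\sqrt5}2$.
\end{theorem}

The Pl\"unnecke--Ruzsa inequality is needed only for Corollary \ref{sines}; see \cite{Pet}.

\begin{theorem}\label{plun}
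If $B\subset\C^*$ is finite and $|BB|=k|B|$, then $|BBB/BB|\leq k^5|B|$.
\end{theorem}

We shall use the Cauchy--Schwarz inequality in the following form.

\begin{lemma}\label{boxes}
Let $\Omega^1,\ldots,\Omega^r$ be measure spaces, each of mass at most $V$. For $i$ in a finite set $I$ and $1\le l\leq r$, let $E_i^l\subseteq\Omega^l$ have measure at least $\beta V>0$. Then for at least $\frac12\beta^{2r}|I|^2$ pairs $(i,j)\in I^2$, each of the $r$ sets $E_i^l\cap E_j^l$ has measure at least $\frac12\beta^{2r}V$.
\end{lemma}

\begin{proof}
Put $E_i=\prod_lE_i^l$. By Cauchy--Schwarz the measures of the sets $E_i\cap E_j$ add up to at least $|I|^2\beta^{2r}V^r$. Each is at most $V^r$, so at least $\frac12\beta^{2r}|I|^2$ of them are at least $\frac12\beta^{2r}V^r$. Each factor of $E_i\cap E_j$ has measure at most $V$, and the claim follows.
\end{proof}

Let $K\subset\C$ be a number field containing $\sqrt{-1}$. For a place $v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\Q$. Give $v$ the mass $[K_v:\Q_v]/[K:\Q]$, and write $\int\cdot\,dv$ for the weighted sum over all places. The archimedean places are complex and have total mass $1$. The product formula says that $\int\log|x|_v\,dv=0$ for $x\in K^*$. \emph{No constant below depends on $K$.}

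Let $\HH_v$ be the set of norms on $K_v^2$, Hermitian if $v$ is archimedean and ultrametric otherwise, scaled so that $\sup|\xi\wedge\xi'|_v/(\|\xi\|\|\xi'\|)=1$. We write $\|\cdot\|_p$ for the norm $p\in\HH_v$ and for its operator norm. With the metric
$$
\rho(p,p')=2\sup_{\xi\neq0}\big|\log(\|\xi\|_p/\|\xi\|_{p'})\big|,
$$
the space $\HH_v$ is hyperbolic three-space in the archimedean case, and the Bruhat--Tits tree otherwise. Its ideal boundary is $K_vP^1$. The following facts are standard; see \cite{BH,GI,Se}, and \cite{Ro} for (c).

\begin{itemize}
\item[(a)] A M\"obius transformation $\tau$ with matrix $g$ acts isometrically, by $\|\xi\|_{\tau p}=|\det g|_v^{1/2}\|g^{-1}\xi\|_p$. One has $\|g\|_p=|\det g|_v^{1/2}e^{\rho(p,\tau p)/2}$. The linear form $\xi\wedge\cdot$ has norm $\|\xi\|_p$.

\item[(b)] The Gromov product $(x|y)_p=\frac12(\rho(p,x)+\rho(p,y)-\rho(x,y))$ extends to the boundary. For distinct boundary points represented by vectors $\xi,\xi'$,
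$$
(x|y)_p=\log\frac{\|\xi\|_p\|\xi'\|_p}{|\xi\wedge\xi'|_v}\geq0.
$$
In the archimedean case this is $-\log\sin(\phi/2)$, where $\phi$ is the angle between $x$ and $y$ at $p$. One has $(x|z)_p\geq\min\{(x|y)_p,(y|z)_p\}-O(1)$, and the centre of an ideal triangle $x_1x_2x_3$ is within $\sum_{i<j}(x_i|x_j)_p+O(1)$ of $p$. Both error terms vanish in a tree.

\item[(c)] (Crofton formula.) A \emph{wall} is a plane in hyperbolic space, or a point of the tree other than a vertex. It has two sides. There is a M\"obius-invariant measure on walls for which the walls separating $x$ from $y$ have measure $\rho(x,y)$. Consequently, the walls separating $p$ from both $x$ and $y$ have measure $(x|y)_p$, also when $x$ or $y$ is on the boundary. Almost no wall passes through a given point, ideal or not.

\item[(d)] $\HH_v$ is a complete CAT(0) space. A nonempty bounded set lies in a unique smallest closed ball, whose centre and radius $r$ are its circumcentre and circumradius. If the set also lies in a ball of radius $r'$, the midpoint inequality shows that the two centres are at most $\sqrt{2(r'^2-r^2)}$ apart.
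\end{itemize}

A \emph{base point} is a family $p=(p_v)$, $p_v\in\HH_v$, in which all but finitely many $p_v$ are the standard norm (Euclidean or maximum). It defines the \emph{height} of $x\in KP^1$, represented by $\xi\in K^2$, and the \emph{displacement} of $\tau\in PGL_2(K)$:
$$
h_p(x)=\int\log\|\xi\|_{p_v}\,dv,\qquad \Delta_p(\tau)=\int\rho(p_v,\tau p_v)\,dv.
$$
By (a), (b) and the product formula,
\begin{equation}\label{pf}
h_p(x)+h_p(y)=\int(x|y)_{p_v}\,dv\geq0\qquad(x\neq y),
\end{equation}
\begin{equation}\label{move}
h_{\tau p}(\tau x)=h_p(x),\qquad |h_p(\tau x)-h_p(x)|\leq\tfrac12\Delta_p(\tau).
\end{equation}
Also $\Delta_p(\sigma\tau^{-1})\leq\Delta_p(\sigma)+\Delta_p(\tau)$. If $\tau$ takes distinct points $x_1,x_2,x_3$ to $y_1,y_2,y_3$, it takes the centre of one ideal triangle to that of the other, whence
\begin{equation}\label{triple}
\Delta_p(\tau)\leq O(1)+2\sum_{i=1}^3\big(h_p(x_i)+h_p(y_i)\big).
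\end{equation}
Among three points of a sphere, two make an angle at most $2\pi/3$. So by \eqref{pf} the heights of three distinct points add up to at least $\frac12\log\frac2{\sqrt3}>\frac3{50}$, and
\begin{equation}\label{floor}
h_p(x)\geq\tfrac1{50}\quad\text{for all but at most two points }x\in KP^1.
\end{equation}

\medskip
The plan is as follows. If an $n$-element set has $o(n^3)$ cross-ratios, then every positive proportion of its quadruples contains many more than $n^5$ congruent pairs. We show first that transformations of small displacement account for only $O(n^5)$ pairs. Next, the product formula forces all sufficiently large subsets of $A$ to be distributed alike at the places of $K$, so that a transformation taking one such subset to another has small displacement. Finally we select quadruples between which almost all congruences are of this kind. The count is free of logarithms because a single threshold governs both the number of these congruences and the meaning of ``sufficiently large''.

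\subsubsection*{Transformations of small displacement}

\begin{lemma}\label{fixed}
There are absolute constants $J\geq2$ and $0<\epsilon_0\leq\frac12$ with the following property. Let $p$ be a base point and $L\geq\frac1{50}$. Suppose that $\tau\in PGL_2(K)$ has order at least $J$, possibly infinite, that $\Delta_p(\tau)\leq2\epsilon_0L$, and that $\tau$ fixes a point $x\in KP^1$ with $h_p(x)\geq L$. Then its other fixed point $x^*$ (equal to $x$ if $\tau$ is parabolic) has $h_p(x^*)\leq-L/2$.
\end{lemma}

\begin{proof}
Let $g\in GL_2(K)$ represent $\tau$, and let $\xi,\xi^*\in K^2$ be eigenvectors representing $x,x^*$, with eigenvalues $\alpha,\alpha^*$. For $1\leq j<J$ the matrix $g^j-\alpha^jI$ has rank one, kernel $K\xi$ and image $K\xi^*$. It is therefore a nonzero multiple of the map $\zeta\mapsto(\xi\wedge\zeta)\xi^*$. Put
$$
\Phi_v=\sum_{j=1}^{J-1}(J-j)\log\frac{\|g^j-\alpha^jI\|_{p_v}}{|\det g|_v^{j/2}},\qquad\rho_v=\rho(p_v,\tau p_v).
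$$
By (a) and the product formula, $\int\Phi_v\,dv=\binom J2(h_p(x)+h_p(x^*))$.

Since $|\alpha|_v\leq\|g\|_{p_v}$, we have $\Phi_v\leq J^3\rho_v$ at non-archimedean places and $\Phi_v\leq J^2+J^3\rho_v$ at archimedean ones. If $v$ is archimedean and $\rho_v=0$, then $g$ is a multiple of a unitary matrix. With $u=\alpha^*/\alpha$, Hadamard's inequality for the Vandermonde determinant then gives
$$
e^{\Phi_v}=\prod_{0\leq i<j<J}|u^i-u^j|_v\leq J^{J/2}.
$$
By continuity and the compactness of $SU(2)$, we have $\Phi_v\leq J\log J$ whenever $\rho_v$ is below a positive threshold depending only on $J$. Hence $\Phi_v\leq J\log J+O_J(\rho_v)$ at all archimedean places, and
$$
h_p(x)+h_p(x^*)\leq\frac{2\log J}{J-1}+O_J(\Delta_p(\tau)).
$$
Choose $J$ to make the first term at most $\frac1{200}\leq L/4$, and then $\epsilon_0$ to make the second at most $L/4$.
\end{proof}

We write congruent pairs as $q=(a,b,c,d)$, $q'=(a',b',c',d')=\tau q$. The transformation $\tau$ is unique.

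\begin{proposition}\label{few}
Let $A\subset K$ have $n$ elements, let $p$ be a base point and $L\geq\frac1{50}$. There are $O(n^5)$ congruent pairs of quadruples in $A$ with $\Delta_p(\tau)\leq\epsilon_0L$ and $h_p(a')\geq L$.
\end{proposition}

\begin{proof}
Let $G=\{\tau\in PGL_2(K):\Delta_p(\tau)\leq\epsilon_0L\}$. If for all $a,a'\in A$ with $h_p(a')\geq L$ at most $J^2$ elements of $G$ take $a$ to $a'$, there are at most $J^2n^5$ pairs.

Otherwise distinct $\tau_0,\ldots,\tau_{J^2}\in G$ all take some $a$ to some such $a'$. Consider the multipliers of the maps $\tau_i\tau_0^{-1}$ at their fixed point $a'$. There are fewer than $J^2$ roots of unity of order less than $J$. So either some multiplier is not among them, or two multipliers coincide and some $\tau_i\tau_j^{-1}$ is parabolic. In both cases Lemma \ref{fixed} applies, and gives a point $z$ with $h_p(z)\leq-L/2$. For every $\tau\in G$ we have $h_p(\tau z)<0$ by \eqref{move}, and so $\tau z=z$ by \eqref{pf}.

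Move $z$ to infinity, and let $B$ be the image of $A\setminus\{z\}$. The elements of $G$ become affine maps, whose graphs are distinct lines. A line with $r$ points of $B\times B$ accounts for at most $(r+1)^4$ pairs, and for none unless $3\leq r\leq n$. By Theorem \ref{szt} and dyadic summation the total is $\ll\sum_{2^j\leq n}n^42^j\ll n^5$.
\end{proof}

\subsubsection*{Cells and equidistribution}
From now until the end of the proof of Theorem \ref{main}, we assume that it is false. There is then a sequence of sets $A$ with $n=|A|\to\infty$ and
\begin{equation}\label{hyp}
|C[A]|=o(n^3).
\end{equation}
Asymptotic notation refers to this sequence, and $n$ is always taken large. The $\Q$-algebra generated by $A$ and the reciprocals of its nonzero differences has a homomorphism to $\overline\Q$, by the Nullstellensatz. This homomorphism is injective on $A$, and maps $C[A]$ onto the cross-ratio set of the image. So we may assume that each $A$ lies in a number field $K$ as above, which varies with $n$.

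\begin{lemma}\label{normal}
After deleting $o(n)$ elements of $A$, there are base points $p$ and numbers $H\geq L\geq\frac1{50}$, with $H/L$ bounded by an absolute constant, such that:

(i) $0\leq h_p(x)\leq H/2$ for all $x\in A$;

(ii) for any sequence of base points $p'$, all but $o(n)$ elements $x\in A$ have $h_{p'}(x)\geq L$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a large absolute constant. Suppose that, along a subsequence and for some base points $p$ and numbers $L'$, there are $\gg n$ elements with $h_p\geq L'$ and $\gg n$ elements with $h_p\leq L'/\Lambda$. Then $L'/\Lambda\geq\frac1{50}$ by \eqref{floor}. Consider the $\gg n^4$ quadruples with $a$ of the first kind and $b,c,d$ of the second. By Cauchy--Schwarz they form $\gg n^8/|C[A]|$ congruent pairs. By \eqref{triple} each pair has $\Delta_p(\tau)\ll L'/\Lambda$, with an absolute constant, so $\Delta_p(\tau)\leq\epsilon_0L'$. In view of \eqref{hyp} this contradicts Proposition \ref{few}.

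Let $\med(p)\geq\frac1{50}$ be a median of $h_p$ on $A$. We have shown that for any sequence of base points, all but $o(n)$ elements of $A$ have height between $\med(p)/\Lambda$ and $\Lambda\med(p)$. Let $H_0=\inf_p\med(p)$, and choose $p$ with $\med(p)\leq2H_0$. Delete its $o(n)$ exceptional elements, and put $H=4\Lambda H_0$ and $L=\max\{\frac1{50},H_0/\Lambda\}$.
\end{proof}

Fix these $p,H,L$, and write $h=h_p$. A \emph{cell} at $v$ is that side of a wall in $\HH_v$ which does not contain $p_v$, together with its ideal points. Let $w_v$ be the measure on cells given by (c), and let $w=\int w_v\,dv$, a measure on the cells at all places. Write $|S|$ for the number of points of $A$ in a cell $S$. For distinct $x,y\in A$, \eqref{pf} becomes
\begin{equation}\label{design}
w\{S\ni x,y\}=h(x)+h(y)\leq H.
\end{equation}
Summing over $y$ gives, for real $m\geq2$,
\begin{equation}\label{degree}
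w\{S\ni x:\,|S|\geq m\}\leq\frac{2n}mH.
\end{equation}
Let $\mu$ be the uniform probability measure on $A$. We measure the contribution of the cells with fewer than $m$ points by
$$
t_m(x)=\frac1n\sum_{y\in A\setminus\{x\}}w\{S\ni x,y:\,|S|<m\},\qquad\bar t_m=\mu(t_m),
$$
where $\nu(f)$ denotes the mean of $f$ with respect to $\nu$. Note that $\bar t_m$ is nondecreasing in $m$ and $\bar t_2=0$.

Let $\nu$ be a probability measure on $A$, and put $\|\nu\|^2=\sum_x\nu(x)^2$. Given $0<\eta<1$, call a cell, or its wall, \emph{bad for $\nu$} if $|\nu(S)-\mu(S)|>\eta$. Call $\nu$ \emph{$\eta$-uniform} if the bad cells have $w$-measure at most $\eta H$.

\begin{lemma}\label{sieve}
Let $2\leq m\leq\eta n$. If
$$
\|\nu\|^2\leq\frac{\eta^3}8\cdot\frac mn\qquad\text{and}\qquad\nu(t_m)\leq\frac{\eta^3}8H,
$$
then $\nu$ is $\eta$-uniform.
\end{lemma}

\begin{proof}
Put $\sigma=\nu-\mu$ and $F(S)=\sum\sigma(x)\sigma(y)$, summed over ordered pairs of distinct $x,y\in A\cap S$. Since $\sigma$ has total mass zero, \eqref{design} gives
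$$
\int F\,dw=\sum_{x\neq y}\sigma(x)\sigma(y)(h(x)+h(y))=-2\sum_x\sigma(x)^2h(x)\leq0.
$$
For $|S|\geq m$, write $F(S)=\sigma(S)^2-\sum_{x\in S}\sigma(x)^2$. By \eqref{degree} and $\|\sigma\|\leq\|\nu\|$, the subtracted term has integral at most $\eta^3H/4$ over these cells. For $|S|<m$, use
$$
F(S)\geq\sum_{x\neq y\in S}\nu(x)\nu(y)-2\sum_{x\neq y\in S}\nu(x)\mu(y).
$$
Here the subtracted term has integral $2\nu(t_m)\leq\eta^3H/4$. Therefore
$$
\int_{|S|\geq m}\sigma(S)^2\,dw+\int_{|S|<m}\,\sum_{x\neq y\in S}\nu(x)\nu(y)\,dw\leq\frac{\eta^3}2H.
$$
On a bad cell with $|S|\geq m$ the first integrand exceeds $\eta^2$. On a bad cell with $|S|<m$ we have $\mu(S)<\eta$, hence $\nu(S)>\eta$, and the second integrand is at least $\eta^2-\|\nu\|^2\geq\eta^2/2$.
\end{proof}

\begin{lemma}\label{rigid}
There are an absolute constant $\eta_0>0$ and a base point $p^*$ with the following property. If $\tau\in PGL_2(K)$, and $\nu$ and $\tau_*\nu$ are both $\eta_0$-uniform probability measures on $A$, then $\Delta_{p^*}(\tau)\leq\epsilon_0L$.
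\end{lemma}

\begin{proof}
Let $R\geq8$ be a large integer and $\eta_0=R^{-2}$. Put $B_v=w_v\{S:\mu(S)\geq\frac14\}$. Each of these cells contains at least $\frac1{20}$ of the pairs of distinct points of $A$. So $\int B_v\,dv\leq20H$ by \eqref{design}, and $B_v=0$ for all but finitely many $v$.

Fix $v$. For $\frac12\leq\theta\leq\frac34$ and $y\in\HH_v$, let $f_\theta(y)$ be the measure of the walls having a side $W$ with $\mu(W)>\theta$ and $y\notin W$. It is nonincreasing in $\theta$, and
\begin{equation}\label{proper}
f_\theta(p_v)\leq B_v,\qquad\rho(p_v,y)\leq f_\theta(y)+B_v.
\end{equation}
For the second inequality, note that the wall of a cell $S\ni y$ with $\mu(S)<\frac14$ is counted by $f_\theta(y)$. The sets
$$
Y_j=\{y\in\HH_v:\ f_{1/2+2j\eta_0}(y)\leq(1+j/R)B_v\},\qquad0\leq j\leq R,
$$
therefore increase with $j$, contain $p_v$, and lie within $3B_v$ of $p_v$. Their circumradii $r_j$ are at most $3B_v$, so $r_{j+1}^2-r_j^2\leq9B_v^2/R$ for some $j<R$. Let $p_v^*$ be the circumcentre of this $Y_j$. Then $\rho(p_v,p_v^*)\leq3B_v$, so $p^*$ is a base point.

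Now take $\nu$ and $\tau$ as in the statement. Let $\beta_v$ be the measure of the walls at $v$ that are bad for $\nu$, plus that of the walls bad for $\tau_*\nu$. Thus $\int\beta_v\,dv\leq2\eta_0H$. Outside a set of walls of measure $\beta_v$ we have
$$
\mu(\tau^{-1}W)\geq\nu(\tau^{-1}W)-\eta_0=\tau_*\nu(W)-\eta_0\geq\mu(W)-2\eta_0.
$$
Hence
\begin{equation}\label{almost}
f_{\theta+2\eta_0}(\tau y)\leq f_\theta(y)+\beta_v.
\end{equation}

If $\beta_v\leq B_v/R$, then $\tau Y_j\subseteq Y_{j+1}$. Both $Y_j$ and $\tau Y_j$ have circumradius $r_j$. By (d), their circumcentres $p_v^*$ and $\tau p_v^*$ lie within $\sqrt{18/R}\,B_v$ of that of $Y_{j+1}$, so $\rho(p_v^*,\tau p_v^*)\leq9B_v/\sqrt R$.

If $\beta_v>B_v/R$, then \eqref{proper} and \eqref{almost} give $\rho(p_v,\tau p_v)\leq2B_v+\beta_v$. Hence $\rho(p_v^*,\tau p_v^*)\leq8B_v+\beta_v\leq9R\beta_v$.

Altogether $\Delta_{p^*}(\tau)\leq180H/\sqrt R+18H/R$. As $H\ll L$, this is at most $\epsilon_0L$ for a suitable absolute $R$.
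\end{proof}

\subsubsection*{Small cells}
We next show that cells with $o(n)$ points carry a positive proportion of the height.

\begin{proposition}\label{small}
Along a subsequence, there is $m=o(n)$ with $\bar t_m\gg H$.
\end{proposition}

\begin{proof}
Suppose not. By monotonicity and a diagonal argument,
\begin{equation}\label{nosmall}
\lim_{\theta\to0}\ \limsup_{n\to\infty}\ \bar t_{\theta n}/H=0.
\end{equation}
Let $q=(a,b,c,d)$ be a uniformly random quadruple in $A$, with cross-ratio $\lambda$. A given value of $\lambda$ has probability $O(1/n)$, since $a,b,c,\lambda$ determine $d$.

\emph{Step 1.} Let $k(q)$ be the number of quadruples with the same $a,b,\lambda$ as $q$. We claim that $k(q)$ is bounded in probability. Since
$$
\frac{d-a}{d-b}=(1-\lambda)\frac{c-a}{c-b},
$$
we have $d=\tau c$, where $\tau$ fixes $a$ and $b$ and has multiplier $1-\lambda$ at $a$. Let $\nu$ be the law of $c$ conditional on $a,b,\lambda$. The conditional law of $d$ is $\tau_*\nu$, and both are uniform on $k(q)$ points. Moreover $\E\,\nu(t_m)=\E\,\tau_*\nu(t_m)=\bar t_m$ for each $m$.

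Given $\epsilon>0$, by \eqref{nosmall} and Markov's inequality there is a fixed $\theta\leq\eta_0$ such that $\nu(t_{\theta n})$ and $\tau_*\nu(t_{\theta n})$ are at most $\eta_0^3H/8$ with probability at least $1-\epsilon$. With probability $1-o(1)$, the order of $\tau$ is at least $J$ and $h_{p^*}(a),h_{p^*}(b)\geq L$. When all these events occur, $k(q)<8/(\eta_0^3\theta)$. For otherwise Lemmas \ref{sieve} and \ref{rigid} would give $\Delta_{p^*}(\tau)\leq\epsilon_0L$, and Lemma \ref{fixed} would give $h_{p^*}(b)<0$. This proves the claim.

\emph{Step 2.} Let $k'(q)$ be the number of quadruples with the same $a,\lambda$ as $q$. By \eqref{hyp} the pair $(a,\lambda)$ takes $o(n^4)$ values, so $k'(q)\to\infty$ in probability. Let $\nu_b$ and $\nu_c$ be the laws of $b$ and $c$ conditional on $a,\lambda$. Then
$$
\E\|\nu_b\|^2=\E\,\frac{k(q)}{k'(q)}=o(1).
$$
The same holds for $\nu_c$, because exchanging $b$ and $c$ inverts $\lambda$. Also $\E\,\nu_b(t_m)=\E\,\nu_c(t_m)=\bar t_m$. By \eqref{nosmall}, Markov's inequality and Lemma \ref{sieve}, for each fixed $\eta$ both measures are $\eta$-uniform with probability $1-o(1)$.

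\emph{Step 3.} With Gromov products taken at $p_v$,
$$
-\log|\lambda|_v=(a|b)-(a|c)+(d|c)-(d|b).
$$
Reversing the order of the quadruple preserves $\lambda$ and exchanges the two differences on the right. So the expectation of $(a|b)-(a|c)$ given $\lambda$ is $-\frac12\log|\lambda|_v$. Its expectation given $a,\lambda$ is $\int_{S\ni a}(\nu_b(S)-\nu_c(S))\,dw_v$. Since $\Ht(\lambda)=\frac12\int\big|\log|\lambda|_v\big|\,dv$, Jensen's inequality yields
$$
\E\Ht(\lambda)\leq\E\int_{S\ni a}|\nu_b(S)-\nu_c(S)|\,dw.
$$
The integral is always at most $2H$, by \eqref{design}. Cells with $|S|<\theta n$ contribute $O(\bar t_{\theta n})$ to its expectation. The remaining cells containing $a$ have measure at most $2H/\theta$, by \eqref{degree}. They contribute at most $2\eta H+4\eta H/\theta$ when both measures are $\eta$-uniform. Letting $n\to\infty$, then $\eta\to0$, then $\theta\to0$, we obtain
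$$
\E\Ht(\lambda)=o(H).
$$

Fix $a,b,c$ for which the average of $\Ht(\lambda)$ over $d$ is $o(H)$. Let $p'$ be the preimage of the standard base point under the M\"obius transformation $d\mapsto[a,b,c,d]$. By \eqref{move}, $h_{p'}(d)\leq\Ht(\lambda)+1$. Lemma \ref{normal}(ii) now gives $L\leq1+o(H)$, so $H=O(1)$ and $\E\Ht(\lambda)=o(1)$. But $1-\lambda=[a,d,c,b]$ has the same law as $\lambda$. This contradicts Theorem \ref{zagier}.
\end{proof}

Once a threshold $m$ has been chosen, we call a cell \emph{small} if $|S|<m$. The next lemma chooses it. For a family $\U$ of cells, write $\U[x]$ for those that contain $x$.

\begin{lemma}\label{scales}
Along a subsequence, there are a fixed $0<\delta<1$, numbers $2\leq m=o(n)$ and $2\leq M\leq\sqrt n$, and a set $A_0\subseteq A$ of $n-o(n)$ elements, such that:

(i) $\bar t_m\geq\delta H$ and $\bar t_M\leq\eta_0^3H/16$;

(ii) for each fixed $0<\gamma<1$, uniformly over families $\U$ of small cells with $w(\U)\leq H$, the set
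$$
N_\gamma(\U)=\{x\in A_0:\ w(\U[x])\geq\gamma H\}
$$
has $O_\gamma(M)$ elements;

(iii) either $M=O(1)$, or $\bar t_{m_0}=o(H)$ for every fixed $m_0$.
\end{lemma}

\begin{proof}
If $\bar t_{m_1}\neq o(H)$ for some constant $m_1$, fix such an $m_1$. If there is none, put $m_1=\sqrt n$.

Suppose first that $\bar t_{m_1}\neq o(H)$. Pass to a subsequence on which $\bar t_{m_1}>\delta H$, with a fixed positive $\delta\leq\eta_0^3/16$. Let $M$ be the largest integer with $\bar t_M\leq\delta H$, so that $2\leq M<m_1$. Put $m=M+1$ and $A_0=A$. A small cell has at most $M$ points, so $\gamma H|N_\gamma(\U)|\leq Mw(\U)\leq MH$.

In the remaining case $\bar t_{\sqrt n}=o(H)$. Put $M=\sqrt n$, take $m$ and $\delta$ from Proposition \ref{small}, and let $A_0=\{x:t_M(x)\leq\sqrt{\bar t_MH}\}$. Only (ii) needs proof. Let $\nu$ be the uniform measure on $N_\gamma(\U)$, assumed nonempty, so that $\int_\U\nu(S)\,dw\geq\gamma H$. Put $\eta=\gamma/3$. If $\nu$ were $\eta$-uniform, this integral would be at most $\eta H+(\eta+m/n)H<\gamma H$. As $\nu(t_M)=o(H)$, the first hypothesis of Lemma \ref{sieve}, with threshold $M$, must fail. Thus $|N_\gamma(\U)|<8\eta^{-3}n/M=8\eta^{-3}M$.
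\end{proof}

From here on, implied constants may depend on $\delta$ and on the sequence. For distinct $x,y\in A$ put
$$
T_v(x,y)=w_v\{\text{small }S\ni x,y\},\qquad T(x,y)=\int T_v(x,y)\,dv\leq H,
$$
and let $T(x,x)=0$. The mean of $T$ on $A^2$ is $\bar t_m\geq\delta H$.

Order the small cells at $v$ containing $x$ according to where the ray from $p_v$ to $x$ enters them, nearest to $p_v$ first. They have infinite measure, since those containing a second point of $A$ have finite measure, and the entry point has no atoms. So for each $t\geq0$ there is an initial segment $\U_v(x,t)$ of $w_v$-measure $t$. For $x',x,y\in A$ with $x\neq y$, define
$$
\U(x';x,y)=\bigcup_v\U_v\big(x',T_v(x,y)\big).
$$
This is a family of small cells containing $x'$, of measure $T(x,y)\leq H$. Finally, let $e(x,y)$ be the total mass of the archimedean places with $T_v(x,y)>0$.

\begin{lemma}\label{nested}
The mean of $e(x,y)$ over pairs of distinct points of $A$ is $o(1)$. For $x\neq y$ and $x'\neq y'$ in $A$,
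$$
w\big(\U(x';x,y)[y']\big)\geq\int\min\{T_v(x,y),T_v(x',y')\}\,dv-O(e(x',y')).
$$
\end{lemma}

\begin{proof}
The first claim follows by the sampling argument of Clarkson and Shor \cite{CS}. At an archimedean place, cells cut out caps on the sphere. Keep each point of $A$ independently with probability $1/m$. If two points lie in a cap containing fewer than $m$ points of $A$, then with probability $\gg m^{-2}$ they are the only points kept in that cap. In that event they span an edge of the convex hull of the sample. The expected number of edges is at most $3n/m$. So there are $O(mn)=o(n^2)$ such pairs at each archimedean place.

For the second claim, fix $v$. Let $k=(x'|y')_{p_v}$, and let $z$ be the point at distance $k$ along the ray from $p_v$ to $x'$. The families $\{S\ni z\}$ and $\{S\ni x',y'\}$ both have measure $k$. Their intersection has measure $(z|y')_{p_v}\geq k-O(1)$, by (b) and (c). Hence the small cells containing $z$ form an initial segment of measure at least $T_v(x',y')-O(1)$, and apart from a set of measure $O(1)$ they all contain $y'$. It follows that
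$$
w_v\big(\U_v(x',t)[y']\big)\geq\min\{t,T_v(x',y')\}-O(1).
$$
The error term is absent if $v$ is non-archimedean, and is not needed if $T_v(x',y')=0$. Take $t=T_v(x,y)$ and integrate over $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We find $\gg n^8/|C[A]|$ congruent pairs of a special kind, and then show that there are only $O(n^5)$ of them, contrary to \eqref{hyp}. Put
$$
\delta_1=\delta^3/32,\qquad\beta=\delta_1/12,\qquad\gamma=\beta^6.
$$

\emph{Step 1: choosing the quadruples.} If $M=O(1)$, call the pairs $(a,b),(a,c),(a,d)$ of a quadruple \emph{marked}. Otherwise mark $(a,b),(a,c),(b,c)$. We claim that $\gg n^4$ quadruples satisfy
\begin{equation}\label{marked}
T(x,y)\geq\delta_1H\quad\text{for all three marked pairs }(x,y).
\end{equation}
In the first case this follows from convexity, since $T\geq\delta H/2$ on at least $\delta n^2/2$ pairs.

In the second case let $m_0=32/\delta^3$, and let $T'\leq T$ be the part of $T$ coming from cells with $|S|\geq m_0$. By Lemma \ref{scales}(iii) its mean is at least $\delta H/2$. So the symmetric matrix $T'$ has an eigenvalue at least $\delta nH/2$. It becomes a Gram matrix when we add the diagonal entries $w\{S\ni x:m_0\leq|S|<m\}$. By \eqref{degree}, all its eigenvalues are therefore at least $-2nH/m_0$. The sum of their squares is at most $(nH)^2$, and so
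$$
\tr(T'^3)\geq\Big(\frac{\delta^3}8-\frac2{m_0}\Big)(nH)^3=2\delta_1(nH)^3.
$$
Thus at least $\delta_1n^3$ triples have $T(a,b)T(a,c)T(b,c)\geq\delta_1H^3$, which implies \eqref{marked}. In this case $d$ is still free, and we require in addition that
\begin{equation}\label{goodd}
t_M(d)\leq\eta_0^3H/8.
\end{equation}
By Lemma \ref{scales}(i) this holds for at least half of the elements $d\in A$.

\emph{Step 2: removing atypical quadruples.} For a quadruple $q$, let $\ell_v(q)$ be the measure of the walls in $\HH_v$ with two of its points on each side. By M\"obius invariance it depends only on the cross-ratio of $q$, and $\int\ell_v\,dv\leq6H$ by \eqref{design}. A small cell containing a pair $x,y$ from $q$ either contributes to $\ell_v(q)$ or contains a third point of $q$. For a random quadruple, the cells of the latter kind have expected $w$-measure $O(Hm/n)=o(H)$.

By this observation and Lemmas \ref{normal}, \ref{scales} and \ref{nested}, we can discard $o(n^4)$ quadruples so that the rest lie in $A_0$, have $h_{p^*}(a)\geq L$, and satisfy
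\begin{equation}\label{typical}
\int\min\{T_v(x,y),\ell_v(q)\}\,dv\geq\frac{\delta_1}2H,\qquad e(x,y)=o(1)
\end{equation}
uniformly for all marked pairs.

For distinct $x,y\in A_0$ let
$$
N(x,y)=\big\{z\in A_0\setminus\{x,y\}:\ w\{\text{small }S\ni x,y,z\}\geq\tfrac12\gamma^4H\big\}.
$$
By \eqref{design} and Lemma \ref{scales}(ii), $|N(x,y)|\ll M$. The relation $z\in N(x,y)$ is symmetric in $x,y,z$. Summing over distinct elements of $A_0$, we get
$$
\sum_{a,b,c}|N(a,c)\cap N(b,c)|\leq\sum_{c,z}|N(c,z)|^2\ll n^2M^2\leq n^3.
$$
So after discarding at most half of the remaining quadruples we also have
\begin{equation}\label{transverse}
|N(a,c)\cap N(b,c)|=O(1).
\end{equation}
Let $\QQ$ be the resulting set of $\gg n^4$ quadruples.

\emph{Step 3: linked pairs.} Call a congruent pair $q,q'\in\QQ$ \emph{linked} if
\begin{equation}\label{link}
y'\in N_\gamma\big(\U(x';x,y)\big)
\end{equation}
for each marked pair $(x,y)$ of $q$ and the corresponding pair $(x',y')$ of $q'$.

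Let $\QQ_\lambda$ consist of the quadruples in $\QQ$ with cross-ratio $\lambda$. They all define the same space $\{(v,t):0\leq t\leq\ell_v\}$, whose mass for $dv\,dt$ is at most $6H$. Each marked pair $(x,y)$ of $q\in\QQ_\lambda$ defines in it the subset $\{t\leq T_v(x,y)\}$, of measure at least $6\beta H$ by \eqref{typical}. Apply Lemma \ref{boxes} with $r=3$ and $V=6H$. We find $\gg|\QQ_\lambda|^2$ pairs $q,q'\in\QQ_\lambda$ with
$$
\int\min\{T_v(x,y),T_v(x',y')\}\,dv\geq3\gamma H
$$
for all three marked pairs. Since $e(x',y')=o(1)$ and $H\geq\frac1{50}$, Lemma \ref{nested} shows that these pairs are linked. The number of linked pairs is therefore
\begin{equation}\label{lower}
\gg\sum_\lambda|\QQ_\lambda|^2\gg\frac{n^8}{|C[A]|}.
\end{equation}

\emph{Step 4: there are $O(n^5)$ linked pairs.} If $M=O(1)$, then given $q$ and $a'$, condition \eqref{link} and Lemma \ref{scales}(ii) leave $O(1)$ choices for each of $b',c',d'$, and we are done.

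Otherwise we first count the sextuples $(a,b,c,a',b',c')$ that occur in linked pairs. Given $a,b,c,a'$, there are $O(M)$ choices of $b'$, by \eqref{link}. Fix one, and let $Z$ be the set of the $c'$ that then occur. Put $\U=\U(a';a,c)$ and $\U'=\U(b';b,c)$. These families have measure at most $H$, and \eqref{link} says that $\U[z]$ and $\U'[z]$ have measure at least $\gamma H$ for all $z\in Z$. If $Z$ is nonempty, Lemma \ref{boxes} with $r=2$ gives $c'\in Z$ such that at least $\frac12\gamma^4|Z|$ elements $z\in Z$ satisfy
$$
w(\U[c']\cap\U[z])\geq\tfrac12\gamma^4H,\qquad w(\U'[c']\cap\U'[z])\geq\tfrac12\gamma^4H.
$$
All cells of $\U$ contain $a'$, and all cells of $\U'$ contain $b'$. So every such $z\neq c'$ belongs to $N(a',c')\cap N(b',c')$. As $(a',b',c')$ begins a quadruple in $\QQ$, \eqref{transverse} gives $|Z|=O(1)$. Hence there are $O(n^4M)$ sextuples.

A sextuple determines $\tau$. The linked pairs extending it correspond to a set $X$ of values of $d$, with $d'=\tau d$. The sextuples with $|X|<8\eta_0^{-3}n/M$ account for $O(n^4M\cdot n/M)=O(n^5)$ linked pairs.

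For any other sextuple, let $\nu$ be the uniform measure on $X$. Both $X$ and $\tau X$ consist of points of $A$ satisfying \eqref{goodd}. By Lemma \ref{sieve} with threshold $M$, both $\nu$ and $\tau_*\nu$ are $\eta_0$-uniform. Lemma \ref{rigid} gives $\Delta_{p^*}(\tau)\leq\epsilon_0L$, and we have $h_{p^*}(a')\geq L$. By Proposition \ref{few}, these sextuples also account for $O(n^5)$ linked pairs in total.

Comparison with \eqref{lower} gives $|C[A]|\gg n^3$ along our subsequence, which contradicts \eqref{hyp}.
\end{proof}

The corollaries follow by inserting Theorem \ref{main} into the arguments of \cite{IRR} and \cite{R}, respectively. We give the details.

\begin{proof}[Proof of Corollary \ref{areas}]
We may assume that $0\notin E$ and that $N=|E|$ is large. Let $W=\omega[E]\setminus\{0\}$. Suppose that $E$ meets $k\geq2$ lines through the origin, in $u_1\geq\dots\geq u_k$ points. Clearly $u_1\leq|W|$.

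Pick one point $e$ of $E$ in each direction. The $k|W|$ lines $\{x:\omega(e,x)=t\}$, $t\in W$, are distinct, and each point of $E$ is on $k-1$ of them. If $k\geq\sqrt N$, Theorem \ref{szt} gives $|W|\gg\sqrt{Nk}\geq N^{3/4}$.

Suppose that $k<\sqrt N$, and let $4\leq j\leq k$. The first $j$ directions, as points of $\C P^1$, determine $\gg j^3$ cross-ratios. Fix one quadruple of directions for each, and choose points $e_1,\ldots,e_4\in E$ in these directions, in at least $u_j^4$ ways. The six numbers $t_{il}=\omega(e_i,e_l)\in W$, $i<l$, determine the cross-ratio $t_{12}t_{34}/(t_{13}t_{24})$, hence the directions, and then the four points up to a common sign. They satisfy
$$
t_{12}t_{34}-t_{13}t_{24}+t_{14}t_{23}=0.
$$
For fixed $t_{14},t_{23}$, this equation has $O(|W|^{8/3})$ solutions by Theorem \ref{szt}. So $j^3u_j^4\ll|W|^{14/3}$, and
$$
N=\sum_ju_j\ll|W|^{7/6}\sum_{j\leq k}j^{-3/4}\ll|W|^{7/6}N^{1/8}.
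$$
Again $|W|\gg N^{3/4}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sines}]
We may assume that $|A|$ is large. Let $B=\sin D\setminus\{0\}$, so that $|D|\ll|B|\ll|A|^2$, and write $|BB|=k|B|$. The cross-ratios of the set $\{e^{2ia}:a\in A\}$ are the numbers
$$
\frac{\sin(a-b)\sin(c-d)}{\sin(a-c)\sin(b-d)}.
$$
They form a set $C\subseteq BB/BB$ with $1-C=C$, and $|C|\gg|B|^{3/2}$ by Theorem \ref{main}. Theorem \ref{plun} gives $|BC|\leq k^5|B|$.

For $s,s'\in B$, the line $x/s+y/s'=1$ contains the $|C|$ points $(s\lambda,s'(1-\lambda))$, $\lambda\in C$, of $BC\times BC$. By Theorem \ref{szt},
$$
|BC|\gg\min\{|C|^{3/4}|B|^{1/2},\,|C|^{1/2}|B|\}\gg|B|^{13/8}.
$$
Hence $k\gg|B|^{1/8}$.
\end{proof}

\section{More on Conjecture \ref{conj}}

Theorem \ref{main} holds, with the same constant, for subsets of the projective line over any field of characteristic zero. Indeed, a finitely generated field of characteristic zero embeds in $\C$, and a M\"obius transformation moves a finite set away from infinity.

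The proof does not supply a numerical value of $\kappa$. Regular polygons show that it cannot exceed $\frac18$. The cross-ratio of a quadruple of $n$th roots of unity is unchanged by the $2n$ maps $z\mapsto\zeta z^{\pm1}$, $\zeta^n=1$, and by the Klein four-group permuting the entries. The resulting group of order $8n$ acts freely outside $O(n^3)$ quadruples, and all its orbits have at least $2n$ elements. So there are at most $n^3/8+O(n^2)$ cross-ratios. We do not know whether $\frac18$ is the asymptotically correct constant.

Finally, we make no claim that a set of $n$ points has only $O(n^5)$ congruent pairs of quadruples in all. The argument bounds only the linked pairs in a selected family. Corollary \ref{areas} also remains short of the nearly linear bound conjectured in \cite{IRR}. Since Theorem \ref{main} is sharp, further progress there will need more than a count of cross-ratios.

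\end{document}
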